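\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf\Large Morse Index and Potential Energy of Entire Solutions\\
of the Planar Ginzburg--Landau Equation\footnotetext{
2020 \emph{Mathematics Subject Classification}. Primary 35Q56; Secondary 35B08, 35B35, 35B53.
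\endgraf \emph{Key words and phrases}. Ginzburg--Landau equation, Morse index,
stable solution, potential energy, vortex, Hopf differential.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.8cm}
{\small {\bf Abstract}\quad
A smooth solution $u:\R^2\to\C$ of $-\Delta u=u(1-|u|^2)$ is now known to have finite
potential energy exactly when $|u|\to1$ at infinity, and Liu and Zhao have classified the
stable solutions with this property. In this article, we assume only that the means of
$(1-|u|^2)^2$ over some sequence of expanding disks stay below a small absolute constant. This
covers every solution with subquadratic energy growth. We prove that, except for the radial
vortices of degree $\pm1$, the Morse index of such a solution is bounded above and below
by absolute multiples of
$$
\inf_{m\in[0,1]}\int_{\R^2}\left(1-|u|^2-m\right)^2dx.
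$$
Consequently, the stable solutions in this class are plane waves and radial vortices of
degree $\pm1$, and the solutions of finite index either have finite potential energy or come
from finite energy travelling waves of the Gross--Pitaevskii equation. Moreover, every solution
with $|u|\to1$ and degree $|d|\ge2$, radial or not, has Morse index comparable to $d^2$. The proof
combines an exact form of Earnshaw's instability for vortices, a localization of the inequality of
Liu and Zhao, and a Campanato-type decay for the Hopf differential.}
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction and main results}

Entire solutions of the Ginzburg--Landau equation describe the vortices of a superfluid at the
scale of their cores (see, for example, \cite{bbh,pr}). In this article, a \emph{solution} is a
smooth map $u:\R^2\to\C$ such that
\begin{equation}\label{GL}
-\Delta u=u\left(1-|u|^2\right)\quad\text{in}\quad\R^2.
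\end{equation}
Brezis, Merle, and Rivi\`ere \cite{bmr} showed that a solution with finite potential energy,
\begin{equation}\label{finite}
\int_{\R^2}\left(1-|u|^2\right)^2dx<\infty,
\end{equation}
satisfies
\begin{equation}\label{limit}
|u(x)|\to1\quad\text{as}\quad|x|\to\infty,
\end{equation}
and that the integral in \eqref{finite} equals $2\pi d^2$, where $d$ is the degree of $u$ at infinity.
The converse implication from \eqref{limit} to \eqref{finite}, Open Problem 2.5 of Brezis
\cite{b23}, was recently proved by Lin, Yang, Yang, Yuan, and Zhang \cite{lyyyz} and,
independently, by Chen, Wei, Yan, and Yang \cite{cwyy}.

The basic example is $U(re^{i\theta}):=f(r)e^{i\theta}$, where $f$ increases from $0$ to $1$. We call
$\lambda U(\cdot-a)$ and $\lambda\overline{U}(\cdot-a)$, with $|\lambda|=1$ and $a\in\R^2$, the
\emph{standard vortices}. The second variation of the energy at a solution $u$ is
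$$
Q_u(\phi):=\int_{\R^2}\left[|\nabla\phi|^2-\left(1-|u|^2\right)|\phi|^2
+2\left(\Re(\overline u\phi)\right)^2\right]dx.
$$
The \emph{Morse index} $\ind(u)$ is the supremum of the dimensions of the real subspaces of
$C_{\rm c}^\infty(\R^2;\C)$ on which $Q_u$ is negative definite, and $u$ is \emph{stable} if $\ind(u)=0$.
By Sandier \cite{sa} and Mironescu \cite{mi}, the nonconstant solutions that minimize the energy
on every disk are the standard vortices. Liu and Zhao \cite{lz} have just reached the same
conclusion for stable solutions satisfying \eqref{limit}. The indices of the radial solutions of
degrees two to eight were computed in \cite{dlmwy,re}. However, there also exist nonradial
solutions satisfying \eqref{limit}, by Chen, Liu, Wei, and Yang \cite{clwy}.

Condition \eqref{limit} excludes from the outset solutions with infinitely many vortices,
unbounded nodal lines, or a flow at infinity. It is natural to ask whether a bound on the index
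can replace it. Such a principle holds for complete two-sided minimal surfaces in $\R^3$: finite
index is equivalent to finite total curvature \cite{fc}, and the two quantities are even comparable
in the embedded case \cite{ty,gny}. For the planar Allen--Cahn equation, finite index implies
finitely many ends \cite{ww}.

We prove the corresponding theorem for \eqref{GL}. Every solution satisfies $|u|\le1$, so we may define
$$
\Theta(u):=\liminf_{R\to\infty}\frac1{\pi R^2}\int_{B_R}\left(1-|u|^2\right)^2dx\in[0,1]
\quad\text{and}\quad
\mathcal P(u):=\inf_{m\in[0,1]}\int_{\R^2}\left(1-|u|^2-m\right)^2dx.
$$
The last integral can be finite only for $m=\Theta(u)^{1/2}$. In particular, when $\Theta(u)=0$,
the quantity $\mathcal P(u)\in[0,\infty]$ is the potential energy.

\begin{theorem}\label{main}
There exist positive absolute constants $\varepsilon_0$ and $C$ such that, if $u$ is a solution
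with $\Theta(u)<\varepsilon_0$ and $u$ is not a standard vortex, then
\begin{equation}\label{eq:main}
C^{-1}\mathcal P(u)\le\ind(u)\le C\,\mathcal P(u).
\end{equation}
Neither quantity is assumed to be finite.
\end{theorem}

The first consequence is a classification of stable solutions. The \emph{plane waves} are the
solutions $\lambda\sqrt{1-|k|^2}\,e^{ik\cdot x}$ with $|\lambda|=1$, $k\in\R^2$, and $|k|<1$.

\begin{corollary}\label{c1}
A solution with $\Theta(u)<\varepsilon_0$ is stable if and only if it is a plane wave or a standard
vortex. In particular, a nonconstant stable solution whose energy on $B_R$ is $o(R^2)$ is a standard vortex.
\end{corollary}

\begin{corollary}\label{c2}
A solution with $\Theta(u)<\varepsilon_0$ has finite Morse index if and only if either
\eqref{finite} holds or $u(x)=\sqrt{1-|k|^2}\,e^{ik\cdot x}\Psi(\sqrt{1-|k|^2}\,x)$, where $0<|k|<1$
and $\Psi$ is a finite energy travelling wave of the Gross--Pitaevskii equation, that is,
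$$
\frac{2ik}{\sqrt{1-|k|^2}}\cdot\nabla\Psi+\Delta\Psi+\Psi\left(1-|\Psi|^2\right)=0
\quad\text{and}\quad|\nabla\Psi|,\ 1-|\Psi|^2\in L^2(\R^2).
$$
In particular, an arbitrary solution satisfies \eqref{finite} if and only if
$\Theta(u)=0$ and $\ind(u)<\infty$.
\end{corollary}

\begin{corollary}\label{c3}
There exists an absolute constant $C$ such that every solution satisfying \eqref{limit} and having
degree $|d|\ge2$ obeys $C^{-1}d^2\le\ind(u)\le Cd^2$.
\end{corollary}

The condition $\Theta(u)=0$ alone does not imply \eqref{finite}, as $\tanh(x_1/\sqrt2)$ shows.
Nonconstant travelling waves as in Corollary \ref{c2} exist; see \cite{bs} for small speeds and
\cite{glqw} for all subsonic speeds. Some restriction on $\Theta(u)$ is necessary in Theorem
\ref{main}, because plane waves with $|k|^2>1/3$ are unstable and have $\mathcal P(u)=0$. Our constant
$\varepsilon_0$ is not explicit, and we do not know whether there are stable solutions other
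than plane waves with $\Theta(u)\ge\varepsilon_0$.

The upper bound in \eqref{eq:main} is elementary. The lower bound is proved in three steps.
\begin{itemize}
\item[(i)] We first count the zeros near which $u$ is close to a standard vortex. The interaction
energy of point vortices is harmonic in their positions, which forbids stable equilibria.
This is Earnshaw's principle, used by Serfaty \cite{se} for boundedly many vortices in the
singular limit. We prove an exact version for \eqref{GL}, using Mironescu's quotient $u/U$ \cite{mi}.
It requires no information on $u$ away from the zero in question. A decomposition into annuli
from \cite{gny} then bounds the number of these zeros by $C\ind(u)$.
\item[(ii)] For the other points where $1-|u|^2$ is not small, we use the test functions of
Liu and Zhao \cite{lz}. Their computation, including a sign condition on $f$ that they
verify by interval arithmetic, is an essential input. Without \eqref{limit}, it leaves an error
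term of the wrong sign. We observe that this term is a Hessian determinant and is therefore
quadratically small when the mean of $1-|u|^2$ is small.
\item[(iii)] By (i), (ii), and a covering argument, the set where $1-|u|^2$ is not small acts as
a perturbation in the equation of the Hopf differential. A Campanato iteration, started at
arbitrarily large scales, then gives the result.
\end{itemize}

In Section \ref{s2}, we prove the upper bound and deduce the main results from one integral estimate
(Proposition \ref{key}). Sections \ref{s3} and \ref{s4} carry out (i), and Section \ref{s5}
carries out (ii). Section \ref{s6} contains (iii) and the proof of Proposition \ref{key}.

We close with some notation. We identify $x\in\R^2$ with $z=x_1+ix_2$ and let
$\langle z,z'\rangle:=\Re(z\overline{z'})$. The disk with center $x$ and radius $r$ is $B_r(x)$, and
$B_r:=B_r(0)$. We write $|E|$ for the area of a set $E$ and $(g)_E$ for the mean of $g$ on $E$.
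The letter $C$ stands for positive absolute constants; any further dependence is shown by subscripts.
For a solution $u$, we always let
$$
h:=1-|u|^2,\quad j:=\Im(\overline u\nabla u),\quad
\cH:=|\partial_1u|^2-|\partial_2u|^2-2i\langle\partial_1u,\partial_2u\rangle,
$$
and $L_u\phi:=-\Delta\phi-h\phi+2\langle u,\phi\rangle u$. Then $\dv j=0$ and $L_u(iu)=L_u\partial_ku=0$.
The function $\cH$ is the \emph{Hopf differential}. A quadratic form and its symmetric bilinear
form are denoted by the same letter.

\section{Proofs of Theorem \ref{main} and its corollaries}\label{s2}

We start with bounds valid for all solutions.

\begin{lemma}\label{pointwise}
Every solution is real analytic and satisfies $0\le h\le1$,
\begin{equation}\label{bounds}
|\nabla u|^2\le h,\quad\text{and}\quad|\nabla^2u|^2+|\nabla h|+|\nabla^2h|\le Ch.
\end{equation}
Either $h\equiv0$ or $h>0$ everywhere. The set of all solutions is compact in $C^\infty_{\rm loc}(\R^2)$.
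\end{lemma}

\begin{proof}
For $|u|\le1$, see \cite{b11}. Analyticity and compactness then follow from elliptic regularity.
The first inequality in \eqref{bounds} is due to Smyrnelis \cite{sm}. By \eqref{GL},
\begin{equation}\label{heq}
\left(1-\tfrac12\Delta\right)h=|\nabla u|^2+h^2.
\end{equation}
Thus $|\Delta h|\le2h$, and Harnack's inequality gives $|\nabla u|^2\le h\le Ch(x)$ on $B_3(x)$.
The remaining bounds follow from interior estimates, first for $L_u\partial_ku=0$ and then for \eqref{heq}.
\end{proof}

The Hopf differential satisfies
\begin{equation}\label{hopf}
\partial_{\overline z}\cH=\tfrac12\partial_z\left(h^2\right)\quad\text{and}\quad
0\le|\nabla u|^2-|\cH|\le2\left|\nabla|u|\right|^2,
\end{equation}
the last inequality holding where $u\ne0$. Indeed, the identity follows from \eqref{GL} by
differentiation, and $|\nabla u|^2-|\cH|$ is twice the square of the smaller singular value of $\nabla u$.

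We also use two standard formulae. For smooth $w:\R^2\to\C$,
\begin{equation}\label{Luw}
L_u(uw)=-u\Delta w-2\sum_{k=1}^2\partial_ku\,\partial_kw+2|u|^2u\Re w.
\end{equation}
If $w$ has compact support, then integration by parts and $\dv j=0$ give $Q_u(uw)=\int q_u(w)\,dx$, where
\begin{equation}\label{q}
q_u(w):=|u|^2|\nabla w|^2+4(\Re w)\,j\cdot\nabla\Im w+2|u|^4(\Re w)^2.
\end{equation}

\begin{proposition}\label{upper}
Every solution satisfies $\ind(u)\le C|\{h>1/16\}|$.
\end{proposition}

\begin{proof}
Where $h\le1/4$, we have $\frac92h\le2|u|^4$. Since $|j|^2\le|u|^2h$, Young's inequality gives
$q_u(w)\ge\frac19|u|^2|\nabla w|^2$ there. Let $\chi_1$ and $\chi_2$ be fixed smooth functions of $h$
such that $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ on $\{h\le1/8\}$, and $\chi_1=0$ on $\{h\ge1/4\}$. Let $S$ be the
union of those squares of a grid of mesh $l$ which meet $\{h\ge1/8\}$. For $\phi\in C_{\rm c}^\infty$,
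we apply the bound on $q_u$ to $w=\chi_1\phi/u$ and obtain
$$
Q_u(\phi)=\sum_{k=1}^2\left[Q_u(\chi_k\phi)-\int_{\R^2}|\nabla\chi_k|^2|\phi|^2\,dx\right]
\ge\int_S\left(\frac1{18}|\nabla\phi|^2-C|\phi|^2\right)dx,
$$
with $C$ independent of $l$. Let $l$ be a small absolute constant. Then $S\subset\{h>1/16\}$ by
\eqref{bounds}. Moreover, by Poincar\'e's inequality, $Q_u(\phi)\ge0$ whenever $\phi$ has mean zero on
each square of $S$. Hence $\ind(u)\le2l^{-2}|S|$.
\end{proof}

The following estimate is the core of the article. Its proof is completed in Section \ref{s6}.

\begin{proposition}\label{key}
There exists $\varepsilon_0\in(0,2^{-10})$ with the following property. Let $u$ be a solution
with $\Theta(u)<\varepsilon_0$ and $\ind(u)<\infty$ which is not a standard vortex. Then there exist
$\kappa\in\C$ and $m\in[0,1/2)$ such that $m(1-m)=|\kappa|$ and
\begin{equation}\label{eq:key}
\int_{\R^2}\left(|\cH-\kappa|+|h-m|+|\nabla h|\right)^{4/3}dx\le C\ind(u).
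\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Since $|h-m|\le1$, the lower bound follows from Proposition \ref{key}. If $h-m\in L^2(\R^2)$, then
$m=\Theta(u)^{1/2}<1/32$, and hence $|\{h>1/16\}|\le2^{10}\int(h-m)^2\,dx$. Thus the upper bound follows from
Proposition \ref{upper}.
\end{proof}

\begin{proof}[Proofs of Corollaries \ref{c1}, \ref{c2}, and \ref{c3}]
The standard vortices are stable (see \cite{dfk}) and satisfy \eqref{finite}, so we may exclude them.
By Theorem \ref{main}, $u$ is then stable if and only if $h$ is a constant $m$. In that case,
$u=\sqrt{1-m}\,e^{i\varphi}$ with $\Delta\varphi=0$ and $|\nabla\varphi|^2=m$, so $\varphi$ is affine.
This proves Corollary \ref{c1}.

Both kinds of solutions in Corollary \ref{c2} have $\mathcal P(u)<\infty$ and hence finite index.
Conversely, let $\ind(u)<\infty$. The functions $\cH-\kappa$, $h-m$, and $\nabla h$ in \eqref{eq:key}
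are bounded and Lipschitz, so they tend to $0$ at infinity and belong to $L^2$. If $m=0$, then
\eqref{finite} holds. Let $m>0$. Outside a large disk, put $\rho:=|u|$ and $p:=j/\rho^2$. Then
$$
\cH=(\partial_1\rho-i\partial_2\rho)^2+\rho^2(p_1-ip_2)^2.
$$
Thus $(p_1-ip_2)^2-\kappa/(1-m)$ is square integrable there and tends to $0$. Since $\kappa\neq0$ and the exterior
of a disk is connected, there exists $k\in\R^2$ with $|k|^2=m$ such that $p-k$ has the same two
properties. Hence $|\nabla(e^{-ik\cdot x}u)|^2=|\nabla\rho|^2+\rho^2|p-k|^2$ is integrable. The equation
for $\Psi$ follows by substitution in \eqref{GL}, and Corollary \ref{c2} is proved.

Finally, if \eqref{limit} holds, then $\Theta(u)=0$, and $\ind(u)<\infty$ by Proposition \ref{upper}.
Theorem \ref{main} therefore gives \eqref{finite}, which recovers the result of \cite{cwyy,lyyyz}.
By \cite{bmr}, $\mathcal P(u)=2\pi d^2$, and Corollary \ref{c3} follows from \eqref{eq:main}.
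\end{proof}

\section{Instability of a nearly standard vortex}\label{s3}

In this section, we show that translating one nearly standard vortex, with the rest of the
solution kept in place, lowers the energy in some direction. We use the following known facts
(see \cite[Chapter 3]{pr} and \cite[Lemma A.1]{gps}). We have $f'>0$ on $[0,\infty)$ and, as $r\to\infty$,
\begin{equation}\label{profile}
1-f=\tfrac12r^{-2}+O(r^{-4}),\quad f'=r^{-3}+O(r^{-5}),\quad f''=O(r^{-4}),\quad f'''=O(r^{-5}).
\end{equation}
Moreover, every bounded solution of $L_U\psi=0$ on $\R^2$ is a real linear combination of $iU$,
$\partial_1U$, and $\partial_2U$. Let $\alpha:=f'/f$. We first weaken the boundedness assumption.

\begin{lemma}\label{jacobi}
Let $\psi$ be a smooth solution of $L_U\psi=0$ on $\R^2$, and assume that $w:=\psi/U$ satisfies
$$
\int_{|x|>1}|x|^{-4}\left[|\nabla w|^2+(\Re w)^2\right]dx<\infty.
$$
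Then $\psi$ is a real linear combination of $iU$, $\partial_1U$, and $\partial_2U$.
\end{lemma}

\begin{proof}
The operator $L_U$ commutes with $\psi\mapsto O^{-1}\circ\psi\circ O$ for $O\in O(2)$. By Fourier
decomposition, it suffices to show that $w$ is bounded at infinity when
$w=a(r)\cos n\theta-ib(r)\sin n\theta$ with $n\ge1$, or $w=a(r)+ib(r)$ with $n=0$. By \eqref{Luw},
\begin{align*}
a''+\left(\frac1r+2\alpha\right)a'-\left(\frac{n^2}{r^2}+2f^2\right)a&=-\frac{2n}{r^2}b,\\
b''+\left(\frac1r+2\alpha\right)b'-\frac{n^2}{r^2}b&=-\frac{2n}{r^2}a.
\end{align*}
The assumption and the one-dimensional Sobolev inequality give $a=O(r^{3/2})$ and $nb=o(r^2)$.
On a half-line, compare $\pm a$ with $K+\tau r^2$, where $K$ is large and $\tau\downarrow0$. The first
equation shows that $a$ is bounded, and then that $a'$ is bounded. If $n\ge2$, the same barriers work for
the second equation, because $r\alpha=O(r^{-2})$. If $n=1$, Green's identity on $B_r$ for $\psi$ and
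$\partial_1U$ reads $a'\alpha-a\alpha'+r^{-2}(rb)'=0$. Hence $(rb)'=O(r^{-1})$ and $b$ is bounded.
If $n=0$, Green's identity for $\psi$ and $iU$ gives $b'=0$.
\end{proof}

Next we extend $Q_u$. Let $\phi=\phi_0+uw$, where $\phi_0\in C_{\rm c}^\infty$, $w$ is smooth and
bounded, and $\nabla w,\Re w\in L^2(\R^2)$. Define
\begin{equation}\label{ext}
Q_u(\phi):=Q_u(\phi_0)+2\int_{\R^2}\langle\phi_0,L_u(uw)\rangle\,dx+\int_{\R^2}q_u(w)\,dx.
\end{equation}
Take logarithmic cutoffs $\zeta_R\in C_{\rm c}^\infty(\R^2;[0,1])$, so that $\zeta_R=1$ on $B_R$ and
$\|\nabla\zeta_R\|_{L^2}\to0$. Since
\begin{equation}\label{qbound}
|q_u(w,w')|\le C\left(|\nabla w|+|\Re w|\right)\left(|\nabla w'|+|\Re w'|\right),
\end{equation}
we have $Q_u(\zeta_R\phi)\to Q_u(\phi)$. Thus \eqref{ext} depends only on $\phi$, and it is
nonnegative if $u$ is stable.

Let $\eta>0$ be small. We call $a\in\R^2$ an \emph{$\eta$-vortex} of $u$ of degree $d_a=1$ if, for
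some $\lambda$ with $|\lambda|=1$, the map $\widetilde u:=\overline\lambda u(a+\cdot)$ satisfies
\begin{equation}\label{normal}
\widetilde u(0)=0,\quad\partial_z\widetilde u(0)\in(0,\infty),\quad\text{and}\quad
\|\widetilde u-U\|_{L^\infty(B_1)}\le\eta.
\end{equation}
Its \emph{model} is $V_a:=\lambda U(\cdot-a)$. We call $a$ an $\eta$-vortex of degree $d_a=-1$ if it is an
$\eta$-vortex of $\overline u$ of degree $1$, and then we conjugate the model. By compactness and
analyticity, solutions satisfying \eqref{normal} converge to $U$ in $C^\infty_{\rm loc}(\R^2)$ as $\eta\to0$.

Fix a smooth radial function $\chi$, equal to $1$ on $B_1$ and supported in $B_2$, and let
$\chi_a:=\chi(\cdot-a)$. For an $\eta$-vortex $a$ and a unit vector $\nu$, define
\begin{equation}\label{test}
w_\nu^a:=(1-\chi_a)\frac{\partial_\nu V_a}{V_a}\quad\text{and}\quad
\phi_\nu^a:=\chi_a\partial_\nu V_a+uw_\nu^a.
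\end{equation}
Here
\begin{equation}\label{wform}
\frac{\partial_\nu V_a}{V_a}=\partial_\nu\log f(|z-a|)+ig_\nu^a,\quad\text{where}\quad
g_\nu^a:=d_a\Im\frac{\nu}{z-a}.
\end{equation}
By \eqref{profile}, the real part and its first two derivatives are $O(|z-a|^{-3})$ at infinity.
Hence \eqref{ext} applies to $\phi_\nu^a$.

\begin{proposition}\label{earnshaw}
There exists $\eta_1>0$ such that, if a solution $u$ is not a standard vortex and $a$ is an
$\eta_1$-vortex of $u$, then, for every unit vector $\nu$,
$$
Q_u(\phi_\nu^a)+Q_u(\phi_{i\nu}^a)<0.
$$
\end{proposition}

\begin{proof}
The sum is a trace and hence does not depend on $\nu$. Denote it by $\cQ(u)$. If the assertion fails,
then, by symmetry, there is a sequence of solutions $u\to U$, none of them a standard vortex, which
satisfy \eqref{normal} with $\eta\to0$ and have $\cQ(u)\ge0$. Here $a=0$ and $V_a=U$. We omit the index of the sequence.
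Let
$$
v:=\frac uU,\quad s:=|v|^2-1,\quad e:=f^2|\nabla v|^2+f^4s^2,\quad\text{and}\quad
\cE:=\int_{\R^2}(1+r)^{-4}e\,dx.
$$
Since $u(0)=0$, we have $e\le C\|u-U\|_{C^1(B_R)}^2$ on $B_R$ for $R\ge1$. Thus $\cE\to0$ by dominated
convergence. Also $\cE>0$, because $u$ is not a standard vortex. We show that
$\cQ(u)\le-\tau\cE+o(\cE)$ for an absolute constant $\tau>0$, which is a contradiction.

\emph{Step 1.} We claim that, for every fixed $R$,
\begin{equation}\label{escape}
\|u-U\|_{C^1(B_R)}^2=o(\cE),\quad\text{and hence}\quad\int_{\R^2}(1+r)^{-5}e\,dx=o(\cE).
\end{equation}
Let $c$ be the mean of $v$ on $B_2\setminus B_1$, and let $R\ge2$. Apply to $g:=v-c$ the Poincar\'e
inequality on $B_R\setminus B_1$, the trace inequality, and the Hardy-type inequality
$$
\int_{B_1}r^2|g|^2\,dx\le C\int_{B_1}r^2|\nabla g|^2\,dx+C\int_{\partial B_1}|g|^2\,d\theta.
$$
This gives $\|u-cU\|_{L^2(B_R)}\le C_R\cE^{1/2}$. As $||v|-1|\le|s|$, we also get
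$||c|-1|\le C\cE^{1/2}$, so $c$ may be replaced by $\lambda:=c/|c|$. Both $u$ and $\lambda U$ are solutions, so
interior estimates give the same bound in $C^1(B_R)$. Since $\partial_zu(0)$ is real and $\lambda\to1$, it
follows that $|\lambda-1|\le C\cE^{1/2}$.

Consequently, $\cE^{-1/2}(u-U)$ is precompact in $C^1_{\rm loc}(\R^2)$. Any limit $\psi$ solves
$L_U\psi=0$ and, by Fatou's lemma, satisfies the assumption of Lemma \ref{jacobi}. By \eqref{normal},
$\psi(0)=0$ and $\Im\partial_z\psi(0)=0$. These conditions exclude $\partial_1U$, $\partial_2U$, and $iU$.
Thus $\psi=0$, which proves \eqref{escape}.

\emph{Step 2.} We show that the circular means of $s$ are quadratically small. Let
$J:=\Im(\overline v\nabla v)$ and $\widehat\theta:=(-\sin\theta,\cos\theta)$. From
$\Delta v+2U^{-1}\nabla U\cdot\nabla v=f^2sv$, we obtain
$$
\tfrac12\dv\left(f^2\nabla s\right)-f^4s=e+2f^2r^{-1}J\cdot\widehat\theta\quad\text{for }r>0.
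$$
Let $\sigma(r)$, $\mu(r)$, and $\overline e(r)$ be the means on $\partial B_r$ of $s$,
$r^{-1}J\cdot\widehat\theta$, and $e$, respectively. If $v=\sum v_n(r)e^{in\theta}$, then $\mu=r^{-2}\sum n|v_n|^2$. Hence
\begin{equation}\label{mean}
\tfrac12\dv\left(f^2\nabla\sigma\right)-f^4\sigma=\overline e+2f^2\mu\quad\text{and}\quad
f^2|\mu|\le\overline e.
\end{equation}
Take a positive smooth radial function equal to $1$ on $B_1$ and to $r^{-5}$ outside $B_2$.
A sufficiently large fixed dilate $\gamma$ of it satisfies $|\dv(f^2\nabla\gamma)|\le f^4\gamma$. By Kato's
inequality, $-\frac12\dv(f^2\nabla|\sigma|)+f^4|\sigma|\le3\overline e$ for $r>0$. We test this with $\gamma$. The origin and
infinity do not contribute, since $\sigma$ is bounded and $f(r)=O(r)$. By \eqref{escape},
\begin{equation}\label{sigma}
\int_{\R^2}(1+r)^{-5}f^4|\sigma|\,dx\le C\int_{\R^2}\gamma e\,dx=o(\cE).
\end{equation}

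\emph{Step 3.} We estimate the contribution of the core. By \eqref{ext} and \eqref{Luw},
$$
\cQ(u)=\cQ_0(u)+\int_{r>2}\left[q_u(w_1^0)+q_u(w_i^0)\right]dx,
$$
where $\cQ_0(u)$ is the integral on $B_2$ of a polynomial in $(u,\nabla u)$ with smooth coefficients.
The same expression defines $\cQ_0$ on $C^1(\overline B_2;\C)$, and it is invariant under
$u\mapsto O^{-1}\circ u\circ O$ for $O\in O(2)$. Let $\psi_0$ be the average of $u-U$ under this action.
Since $U$ is invariant, the differential of $\cQ_0$ at $U$ takes the same value on $u-U$ and $\psi_0$. Thus
$$
|\cQ_0(u)-\cQ_0(U)|\le C\|\psi_0\|_{C^1(B_2)}+o(\cE).
$$
We have $\psi_0=\beta(r)e^{i\theta}$ with $\beta$ real, and $f^2\sigma-2f\beta$ is the circular mean of
$|u-U|^2$. Hence $\int_{B_3}f^3|\psi_0|\,dx=o(\cE)$ by \eqref{escape} and \eqref{sigma}. Averaging
$L_U(u-U)=O(|u-U|^2)$ gives $\|L_U\psi_0\|_{L^\infty(B_3)}=o(\cE)$. So, for fixed $t\in(0,1)$,
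$$
\|\psi_0\|_{C^1(B_2)}\le C\|\psi_0\|_{L^1(B_3)}+o(\cE)\le Ct^2\|\psi_0\|_{L^\infty(B_t)}+o(\cE).
$$
Taking $t$ small, we conclude that $\cQ_0(u)-\cQ_0(U)=o(\cE)$.

\emph{Step 4.} It remains to treat $r>2$. There, \eqref{q} and \eqref{wform} give
$$
q_u(w_1^0)+q_u(w_i^0)=|u|^2\left[(\alpha')^2+\frac{\alpha^2}{r^2}+\frac2{r^4}\right]
-\frac{4\alpha}{r^2}\,j\cdot\widehat\theta+2\alpha^2|u|^4.
$$
Insert $|u|^2=f^2(1+s)$ and $j=f^2[(1+s)r^{-1}\widehat\theta+J]$, and subtract the same expression for $U$.
By \eqref{profile}, the circular mean of the difference is
$$
r^{-4}(2\sigma-4\mu)+O\left(r^{-6}\right)\left(|\sigma|+\overline e\right).
$$
Moreover, $\cQ(U)=0$, because $\phi_\nu^0=\partial_\nu U$ when $u=U$. Let $\omega\ge0$ be smooth and radial,
with $\omega=0$ on $B_1$ and $\omega=r^{-4}$ for $r\ge2$. We use Step 3, \eqref{escape}, and \eqref{sigma},
and then test \eqref{mean} with $\omega$. This yields
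\begin{equation}\label{Qexp}
\cQ(u)=\int_{\R^2}\omega(2\sigma-4\mu)\,dx+o(\cE)
=-2\int_{\R^2}\omega\left(|\nabla v|^2+s^2\right)dx-8\int_{\R^2}\omega\mu\,dx+o(\cE).
\end{equation}
Since $\nabla^\perp\omega:=\omega'\widehat\theta$ equals $-4r^{-5}\widehat\theta$ for $r\ge2$, we have, for
each fixed $\tau\in(0,1)$,
$$
-8\int_{\R^2}\omega\mu\,dx=2\int_{\R^2}(1-\tau s)J\cdot\nabla^\perp\omega\,dx+o(\cE).
$$
Indeed, the term containing $\tau$ is at most $C\int_{r>1}r^{-5}|s||\nabla v|\,dx=o(\cE)$. Now
$$
\operatorname{curl}\left((1-\tau s)J\right)=2(1-\tau-2\tau s)\det\nabla v,
$$
and $|\nabla v|\le M$ on $\{r\ge1\}$ for an absolute constant $M\ge1$. Take $\tau:=1/(4M^2)$.
Integrating by parts and using $2|\det\nabla v|\le|\nabla v|^2$, we find that
\begin{align*}
-8\int_{\R^2}\omega\mu\,dx
&\le\int_{\R^2}\omega\left[2(1-\tau)|\nabla v|^2+4\tau M|s||\nabla v|\right]dx+o(\cE)\\
&\le\int_{\R^2}\omega\left[(2-\tau)|\nabla v|^2+s^2\right]dx+o(\cE).
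\end{align*}
By \eqref{escape}, $\int\omega(|\nabla v|^2+s^2)\,dx=\cE+o(\cE)$. Thus \eqref{Qexp} gives
$\cQ(u)\le-\tau\cE+o(\cE)$, as required.
\end{proof}

\section{The number of nearly standard vortices}\label{s4}

In this section, we bound the number of $\eta$-vortices of an arbitrary solution by its index.
Proposition \ref{earnshaw} controls the diagonal terms of $Q_u$ on the functions \eqref{test}. The next
lemma bounds the off-diagonal terms from below.

\begin{lemma}\label{pair}
There exists $\eta\in(0,\eta_1]$ such that any two distinct $\eta$-vortices $a$ and $b$ of a solution $u$
satisfy $|a-b|\ge100$ and, for some unit vector $\nu$,
$$
\left|Q_u(\phi_\nu^a,\phi_\nu^b)\right|\ge|a-b|^{-2}.
$$
\end{lemma}

\begin{proof}
The only zero of $U$ is nondegenerate, so $R:=|a-b|\to\infty$ uniformly as $\eta\to0$.
We expand the bilinear form of \eqref{ext}. On $B_2(a)$, \eqref{Luw} and \eqref{wform} give
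$$
L_u(uw_\nu^b)=-2\sum_{k=1}^2\partial_kg_\nu^b(a)\,i\partial_ku+O(R^{-3}).
$$
The terms of $\int q_u(w_\nu^a,w_\nu^b)\,dx$ containing only real parts are $O(R^{-3})$. Furthermore, considering
$B_{R/2}(a)$ and its complement separately, we see that
$$
\int_{\R^2}|\Re w_\nu^a|\left|\nabla\Im w_\nu^b-\nabla g_\nu^b(a)\right|dx\le CR^{-3}\log R.
$$
The same estimates hold with $a$ and $b$ interchanged. Therefore,
$$
Q_u(\phi_\nu^a,\phi_\nu^b)=N+m_\nu^a\cdot\nabla g_\nu^b(a)+m_\nu^b\cdot\nabla g_\nu^a(b)+O(R^{-3}\log R),
$$
where
\begin{align*}
N&:=\int_{\R^2}(1-\chi_a)(1-\chi_b)|u|^2\nabla g_\nu^a\cdot\nabla g_\nu^b\,dx,\\
m_\nu^a&:=\int_{\R^2}\left[-2\chi_a\langle\partial_\nu V_a,i\nabla u\rangle
-|u|^2g_\nu^a\nabla\chi_a+2(\Re w_\nu^a)\,j\right]dx.
\end{align*}
Since $\nabla g_\nu^a\cdot\nabla g_\nu^b=d_ad_b\langle(z-a)^{-2},(z-b)^{-2}\rangle$, the number $N$ does not
depend on $\nu$. By dominated convergence, replacing $u$ by $V_a$ changes $m_\nu^a$ by $o(1)$ as $\eta\to0$.
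For $u=V_a$, polar coordinates give
$$
m_\nu^a=d_a\,i\nu\int_0^\infty\left[4\pi\chi ff'+\pi f^2\chi'+2\pi(1-\chi)ff'\right]dr=\pi d_a\,i\nu.
$$
Hence
$$
Q_u(\phi_\nu^a,\phi_\nu^b)=N-2\pi d_ad_b\Re\frac{\nu^2}{(a-b)^2}+o(R^{-2}).
$$
The values for $\nu=(a-b)/R$ and $\nu=i(a-b)/R$ differ by $[4\pi+o(1)]R^{-2}$. So one of them has
modulus at least $R^{-2}$ when $\eta$ is small.
\end{proof}

From now on, $\eta$ is the absolute constant in Lemma \ref{pair}. For an annulus
$\mathcal A=\{R_0<|x-y|<R_1\}$, let $\mathcal X(\mathcal A)$ be the space of all
$\phi\in C_{\rm c}^\infty(B_{R_1}(y);\C)$ that equal a real constant multiple of $iu$ near $\overline B_{R_0}(y)$.

\begin{lemma}\label{annulus}
There exists an absolute constant $N_0$ with the following property. Assume that $u$ is not a standard vortex,
$1\le R_0<R_1$, and $Q_u\ge0$ on $\mathcal X(\mathcal A)$. Then at most $N_0$ of the $\eta$-vortices of $u$ satisfy
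\begin{equation}\label{inside}
\max\left\{50,\tfrac32R_0\right\}\le|a-y|\le\tfrac23R_1.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $y=0$. Let $\zeta_0$ be a cutoff equal to $1$ on $B_{1.1R_0}$ and supported in $B_{1.2R_0}$.
Let $\zeta_1$ be a cutoff equal to $1$ on $B_{0.8R_1}$ and supported in $B_{R_1}$. We take
$|\nabla\zeta_k|\le C/R_k$. For $a$ as in \eqref{inside}, define
$$
\widetilde w_\nu^a:=\zeta_1\left[w_\nu^a-\zeta_0\left(w_\nu^a-i\Im w_\nu^a(0)\right)\right]
\quad\text{and}\quad
\widetilde\phi_\nu^a:=\chi_a\partial_\nu V_a+u\widetilde w_\nu^a\in\mathcal X(\mathcal A).
$$
The functions $w_\nu^a$ and $\widetilde w_\nu^a$ differ only on $B_{1.2R_0}$ and outside $B_{0.8R_1}$. These two sets
miss $B_2(b)$ for every $b$ satisfying \eqref{inside}. For both functions, $|\nabla w|+|\Re w|$ is at most
$C|a|^{-2}$ on the first set and $C|x|^{-2}$ on the second. Let $t_a:=R_0|a|^{-2}+R_1^{-1}$. By \eqref{qbound},
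for any $a$ and $b$ as in \eqref{inside},
\begin{equation}\label{cut}
\left|Q_u(\widetilde\phi_\nu^a,\widetilde\phi_\nu^b)-Q_u(\phi_\nu^a,\phi_\nu^b)\right|\le Ct_at_b.
\end{equation}
By Proposition \ref{earnshaw} and \eqref{cut}, the nonnegative numbers $Q_u(\widetilde\phi_\nu^a)$ and
$Q_u(\widetilde\phi_{i\nu}^a)$ have sum at most $Ct_a^2$. The Cauchy--Schwarz inequality on $\mathcal X(\mathcal A)$,
\eqref{cut}, and Lemma \ref{pair} now give
$$
|a-b|^{-2}\le Ct_at_b\quad\text{for }a\ne b.
$$
If $|a|,|b|\ge\sqrt{R_0R_1}$, this implies $|a-b|\ge R_1/C$, while $a,b\in B_{R_1}$.
If $|a|,|b|\le\sqrt{R_0R_1}$, it implies $|a^{-1}-b^{-1}|\ge1/(CR_0)$, while $a^{-1},b^{-1}\in B_{1/R_0}$.
In either case, the number of such points is bounded by an absolute constant.
\end{proof}

We need the following special case of \cite[Theorem 1.1]{gny}.

\begin{lemma}\label{GNY}
There exists an absolute constant $c_0>0$ such that, for any finite nonatomic Radon measure $\mathfrak m$ on
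$\R^2$ and any integer $k\ge1$, there are $k$ annuli $\{r_n\le|x-y_n|<r_n'\}$, with $0\le r_n<r_n'$, each of
measure at least $c_0\mathfrak m(\R^2)/k$, for which the sets $\{r_n/2\le|x-y_n|<2r_n'\}$ are pairwise disjoint.
\end{lemma}

\begin{proposition}\label{count}
A solution $u$ that is not a standard vortex has at most $C\ind(u)$ $\eta$-vortices.
\end{proposition}

\begin{proof}
We may assume that $k:=\ind(u)+1$ is finite. Take any $N$ distinct $\eta$-vortices, and apply Lemma \ref{GNY}
to Lebesgue measure on the union of the unit disks around them. Suppose that $c_0N/k>N_0+1$. Then each
annulus meets more than $N_0+1$ of these disks. All but at most one of their centers lie at distance at least
$50$ from $y_n$. These centers satisfy \eqref{inside} for
$$
\mathcal A_n:=\left\{\max\{1,r_n/2\}<|x-y_n|<2r_n'\right\}.
$$
By Lemma \ref{annulus}, there exists $\phi_n\in\mathcal X(\mathcal A_n)$ with $Q_u(\phi_n)<0$.

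The function $L_u\phi_n$ is supported in $\mathcal A_n$. If $l\ne n$, then $\mathcal A_n$ lies in one component of
$\R^2\setminus\mathcal A_l$, on which $\phi_l=t\,iu$ for some $t\in\R$. Hence
$$
Q_u(\phi_n,\phi_l)=t\int_{\R^2}\langle L_u\phi_n,iu\rangle\,dx=0.
$$
Thus $\ind(u)\ge k$, which is false. We have proved that $N\le C[\ind(u)+1]$. Finally, if $N\ge1$, then
$\ind(u)\ge1$ by Proposition \ref{earnshaw}.
\end{proof}

\section{A density estimate}\label{s5}

In this section, we show that, apart from a set controlled by the index, the density of $\{h>\delta\}$ in
a large disk is much smaller than the mean of $h$, provided that this mean is small.

Let $u$ be a nonconstant solution. Since $|u|<1$ and $U$ is a diffeomorphism of $\R^2$ onto $B_1$, we may
define, following Liu and Zhao \cite{lz}, the smooth functions
$$
W:=U^{-1}\circ u,\quad\xi_k:=(\partial_kU)\circ W,\quad\text{and}\quad
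\mathcal D:=\frac{|\nabla W(\nabla W)^T-\mathrm I_2|^2}{1000\,(1+|W|^2)^3}.
$$
Applying \eqref{bounds} to $U$, we have $|\xi_1|^2+|\xi_2|^2\le h$. The inequality in the next lemma is the
pointwise content of \cite[Sections 3--5]{lz}. What we add is the bound on $Z$.

\begin{lemma}\label{LZ}
For every nonconstant solution, there exists a locally Lipschitz vector field $Z$ such that $|Z|\le Ch$ and,
almost everywhere,
\begin{equation}\label{eq:LZ}
\sum_{k=1}^2\langle\xi_k,L_u\xi_k\rangle\le-\mathcal D+|\cH|^2-\frac{h^4}4+\dv Z.
\end{equation}
\end{lemma}

\begin{proof}
We first state precisely what is taken from \cite{lz}. Write $W=\varrho e^{i\vartheta}$ locally, and let
$$
A:=|\nabla\varrho|^2,\quad B:=\varrho^2|\nabla\vartheta|^2,\quad\text{and}\quad
\Gamma:=\varrho\nabla\varrho\cdot\nabla\vartheta.
$$
Define functions of $\varrho$ by
\begin{gather*}
T:=\frac12\left[(f')^2-\frac{f^2}{\varrho^2}\right]-\frac{(1-f^2)^2}4,\qquad
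H:=\frac{(1-f^2)^2}2+2\varrho^2T^2,\\
Y:=\frac{H'}2-\varrho\left\{2T\left[(f')^2+\frac{f^2}{\varrho^2}\right]+\left[(f/\varrho)'\right]^2\right\}-ff'(1-f^2),\\
G:=\frac{20H}{40+9\varrho^2},\qquad M:=\frac{9\varrho H}{40+9\varrho^2}.
\end{gather*}
Let $\mathcal G$ be the symmetric matrix with eigenvalues $G$ and $H-G$ in the directions $W$ and $iW$, respectively. Set
\begin{align*}
(Z_1)_k&:=\sum_{l=1}^2\langle\mathcal G\partial_lW,\partial_k\partial_lW\rangle-\langle\mathcal G\partial_kW,\Delta W\rangle,\\
Z_2&:=\tfrac12\left[(Y+M)A+(H'-Y-M)B\right]\nabla\varrho-(G'-Y)\Gamma\varrho\nabla\vartheta,\\
Z&:=Z_1-Z_2+\left(2\varrho T^2+\tfrac12H'\right)\nabla\varrho.
\end{align*}
These fields extend to locally Lipschitz fields across the null set $\{u=0\}$; see \cite[Section 4.1]{lz}.
Let $\mathcal S\ge0$ be the sum of squares \cite[(4.3)]{lz}. Let $I_1$, $I_2$, and $I_3$ be the integrands on the
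right-hand sides of \cite[(3.5), (4.5), and (4.6)]{lz}. Those three formulae are obtained there by integrating
the identities
\begin{gather*}
\sum_{k=1}^2\langle\xi_k,L_u\xi_k\rangle=I_1+|\cH|^2-\frac{h^4}4+\dv\left(2\varrho T^2\nabla\varrho\right),\\
\mathcal S=I_2+\dv Z_1,\qquad I_3=I_1+I_2+\dv\left(Z_2-\tfrac12H'\nabla\varrho\right).
\end{gather*}
These identities use only the chain rule and equation \eqref{GL} for $u$ and $U$. The assumption \eqref{limit}
serves in \cite{lz} only to integrate them over $\R^2$. The function $I_3$ is a quadratic form in $(A-1,B-1,\Gamma)$
whose coefficients depend only on $\varrho$. By \cite[Lemma 4.1]{lz}, which is a statement about $f$ alone,
$$
I_3\le-\frac{(A-1)^2+(B-1)^2+2\Gamma^2}{1000\,(1+\varrho^2)^3}=-\mathcal D.
$$
Combining these relations gives \eqref{eq:LZ}.

We now bound $Z$. Where $\varrho\le1$, the quantities $\nabla W$, $\nabla^2W$, $1/h$, and all the coefficients above
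are bounded. Let $\varrho\ge1$. By \eqref{profile}, $h=1-f(\varrho)^2$ is comparable to $\varrho^{-2}$,
$-dh/d\varrho$ is comparable to $\varrho^{-3}$, and $d^2h/d\varrho^2=O(\varrho^{-4})$. Thus \eqref{bounds} gives
$$
|\nabla\varrho|+|\nabla^2\varrho|\le C\varrho\quad\text{and}\quad
|\nabla\vartheta|+|\nabla^2\vartheta|\le C\varrho^{-1}.
$$
Hence the components of $\nabla W$ and $\nabla^2W$ are $O(\varrho)$ in the direction $W$ and $O(1)$ in the direction $iW$.
In particular, $A=O(\varrho^2)$, $B=O(1)$, and $\Gamma=O(\varrho)$. Again by \eqref{profile},
$$
T=-\tfrac12\varrho^{-2}+O(\varrho^{-4}),\quad H=\tfrac12\varrho^{-2}+O(\varrho^{-4}),\quad
Y=-\tfrac12\varrho^{-3}+O(\varrho^{-5}),
$$
and $|H'|+|G'|=O(\varrho^{-3})$. It follows that $G=O(\varrho^{-4})$ and $Y+M=O(\varrho^{-5})$.
Therefore every term of $Z$ is $O(\varrho^{-2})=O(h)$.
\end{proof}

The next lemma replaces the global identity $\int(|\cH|^2-h^4/4)\,dx=0$ of \cite{lz}, which fails
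already for plane waves.

\begin{lemma}\label{det}
Let $\zeta\in C_{\rm c}^\infty(B_{2t}(y))$ satisfy $|\nabla^2(\zeta^2)|\le Ct^{-2}$. Then, for every solution,
$$
\left|\int_{\R^2}\zeta^2\left(|\cH|^2-\frac{h^4}4\right)dx\right|\le\frac C{t^2}\left(\int_{B_{2t}(y)}h\,dx\right)^2.
$$
\end{lemma}

\begin{proof}
By \eqref{hopf}, there exists $F:\R^2\to\C$ with $\partial_zF=\cH$ and $\partial_{\overline z}F=h^2/2$. As
$\partial_{\overline z}F$ is real, $\overline F=\nabla\Phi$ for a real function $\Phi$. Then $|\nabla^2\Phi|\le Ch$ and
$$
|\cH|^2-\frac{h^4}4=-\det\nabla^2\Phi=\frac12\partial_1^2\left[(\partial_2\Phi)^2\right]
+\frac12\partial_2^2\left[(\partial_1\Phi)^2\right]-\partial_1\partial_2\left(\partial_1\Phi\,\partial_2\Phi\right).
$$
We may assume that $\nabla\Phi$ has mean zero on $B_{2t}(y)$. It remains to integrate by parts twice and to use the
Sobolev--Poincar\'e inequality $\|\nabla\Phi\|_{L^2}\le C\|\nabla^2\Phi\|_{L^1}$ on this disk.
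\end{proof}

\begin{lemma}\label{gap}
For any $\delta\in(0,1)$, there exists $K_\delta>0$ such that, if a solution has $h(y)>\delta$ and no
$\eta$-vortex in $B_{K_\delta}(y)$, then $\int_{B_1(y)}\mathcal D\,dx\ge1/K_\delta$.
\end{lemma}

\begin{proof}
Otherwise, there are solutions $u_n$ with $h_n(0)>\delta$, no $\eta$-vortex in $B_n$, and
$\int_{B_1}\mathcal D_n\,dx\to0$. A subsequence converges in $C^\infty_{\rm loc}$ to a solution $u$ with $|u|<1$ and
$\mathcal D=0$ on $B_1$. Then $W$ is a rigid motion on $B_1$, and hence $u$ is a standard vortex by analyticity.
Its zero is nondegenerate. So, for large $n$, $u_n$ has a nearby zero which is an $\eta$-vortex, a contradiction.
\end{proof}

\begin{proposition}\label{density}
Let $\delta\in(0,1)$ and $\ell\ge1$. Let $u$ be a nonconstant solution of finite index which is not a
standard vortex, and let $D:=\{h>\delta\}$. Then there exists an open set $\Sigma$ such that
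\begin{equation}\label{Sigma}
|\Sigma|\le C_{\delta,\ell}\ind(u)
\end{equation}
and, for any $y\in\R^2$ and $t\ge4$,
\begin{equation}\label{eq:density}
|D\cap B_t(y)|\le C_\delta\left[\frac1{t^2}\left(\int_{B_{2t}(y)}h\,dx\right)^2
+\left(\frac1t+\frac1{\ell^2}\right)\int_{B_{2t}(y)}h\,dx+|\Sigma\cap B_{2t}(y)|\right].
\end{equation}
\end{proposition}

\begin{proof}
For $n\in\mathbb Z^2$, call the square $S_n:=\ell(n+(-1,1)^2)$ \emph{bad} if $Q_u$ takes a negative value on
$C_{\rm c}^\infty(S_n)$. These squares split into four disjoint families, so at most $4\ind(u)$ of them are bad.
Let $\Sigma$ be the union of the bad squares and of the disks of radius $K_\delta$ centered at the $\eta$-vortices.
Then \eqref{Sigma} follows from Proposition \ref{count}.

Choose real $\varphi_n\in C_{\rm c}^\infty(S_n)$ with $\sum\varphi_n^2=1$ and $\sum|\nabla\varphi_n|^2\le C\ell^{-2}$.
Let $\zeta\in C_{\rm c}^\infty(B_{2t}(y);[0,1])$ equal $1$ on $B_{t+1}(y)$, with $t|\nabla\zeta|+t^2|\nabla^2\zeta|\le C$.
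On the bad squares, we use $Q_u(\phi)\ge-\int|\phi|^2\,dx$. Then
\begin{align*}
-|\Sigma\cap B_{2t}(y)|&\le\sum_{n,k}Q_u(\zeta\varphi_n\xi_k)
=\sum_{n,k}\int_{\R^2}\left[\zeta^2\varphi_n^2\langle\xi_k,L_u\xi_k\rangle+|\nabla(\zeta\varphi_n)|^2|\xi_k|^2\right]dx\\
&\le\int_{\R^2}\zeta^2\sum_k\langle\xi_k,L_u\xi_k\rangle\,dx+C\left(\frac1{t^2}+\frac1{\ell^2}\right)\int_{B_{2t}(y)}h\,dx.
\end{align*}
By Lemmas \ref{LZ} and \ref{det}, $\int\zeta^2\mathcal D\,dx$ is therefore at most $C$ times the bracket in
\eqref{eq:density}. On the other hand, Lemma \ref{gap} and Fubini's theorem give
$$
|(D\setminus\Sigma)\cap B_t(y)|\le\pi K_\delta\int_{B_{t+1}(y)}\mathcal D\,dx.
$$
This proves \eqref{eq:density}.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{s6}

The proposition is trivial for constant solutions. Let $u$, $\delta$, $D$, and $\Sigma$ be as in Proposition
\ref{density}, with $\delta\le1/4$ and $\ell:=\varepsilon^{-1/4}$, where $\varepsilon>0$ is small in terms of $\delta$.
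Both parameters are fixed in Lemma \ref{step}. We first turn \eqref{eq:density} into an estimate that is
unaffected by a constant background.

\begin{lemma}\label{vitali}
Let $m\in[0,\varepsilon]$ and $g:=|h-m|+\varepsilon^{-1/2}\mathbf 1_\Sigma$. If $(g)_{B_r}<\varepsilon/400$, then
$$
|D\cap B_{r/2}|\le C_\delta\,\varepsilon^{1/6}\int_{B_r}|h-m|^{4/3}\,dx+C_{\delta,\varepsilon}|\Sigma|.
$$
\end{lemma}

\begin{proof}
Let $y\in D\cap B_{r/2}$. For $t\in[r/20,r/2]$, we have $(g)_{B_t(y)}<\varepsilon$. On the other hand, by \eqref{bounds},
$g\ge\delta/4>\varepsilon$ on a disk of absolute radius around $y$. Hence there is a largest $t_y\in(0,r/20)$ with
$(g)_{B_{t_y}(y)}=\varepsilon$, and it satisfies $t_y\ge(\delta/\varepsilon)^{1/2}/C\ge1$. By maximality,
$(g)_{B_{10t_y}(y)}\le\varepsilon$. Therefore,
$$
\int_{B_{10t_y}(y)}h\,dx\le C\varepsilon t_y^2\quad\text{and}\quad
|\Sigma\cap B_{10t_y}(y)|\le C\varepsilon^{3/2}t_y^2.
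$$
From \eqref{eq:density} with $t=5t_y$ and from H\"older's inequality, we obtain
$$
|D\cap B_{5t_y}(y)|\le C_\delta\,\varepsilon^{3/2}t_y^2\le C_\delta\,\varepsilon^{1/6}\int_{B_{t_y}(y)}g^{4/3}\,dx.
$$
By Vitali's covering lemma, there is a disjoint subfamily of the disks $B_{t_y}(y)\subset B_r$ whose fivefold
enlargements cover $D\cap B_{r/2}$. Summing over this subfamily proves the lemma.
\end{proof}

Let $\|g\|_r:=[(|g|^{4/3})_{B_r}]^{3/4}$. For $\kappa\in\C$ with $|\kappa|\le1/8$, let $m_\kappa\in[0,1/2)$ solve
$m_\kappa(1-m_\kappa)=|\kappa|$. This is a Lipschitz function of $\kappa$ vanishing at $0$. Define
$$
X(r,\kappa):=\|\cH-\kappa\|_r+\|h-m_\kappa\|_r+\|\nabla h\|_r\quad\text{and}\quad
b(r):=\left(r^{-2}|\Sigma|\right)^{3/4}.
$$

\begin{lemma}\label{step}
There exist positive absolute constants $\theta\le1/8$, $\delta$, $\varepsilon$, $\varepsilon_1$, and $C_1$ such that, if
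\begin{equation}\label{small}
|\kappa|+X(r,\kappa)+b(r)+r^{-1}\le\varepsilon_1,
\end{equation}
then, for some $\kappa'\in\C$,
$$
|\kappa'-\kappa|\le C_1X(r,\kappa)\quad\text{and}\quad X(\theta r,\kappa')\le\tfrac12X(r,\kappa)+C_1b(r).
$$
\end{lemma}

\begin{proof}
The constants are chosen in the order listed. In particular, $\varepsilon_1$ will be so small that
$\theta r\ge1$, $m_\kappa\le\varepsilon$, $m_{\kappa'}\le\delta$, and Lemma \ref{vitali} applies with $m=m_\kappa$.
Write $X:=X(r,\kappa)$ and $N:=\|\mathbf 1_D\|_{r/2}$.

Let $F:=\frac12(h^2-m_\kappa^2)\mathbf 1_{B_{r/2}}$. Then $\|F\|_{r/2}\le CX$. Since $h\le\delta$ outside $D$, we
also have $\|F\|_{r/2}\le C(\delta X+N)$. Let $\mathcal B$ be the Beurling transform, which is bounded on
$L^{4/3}(\R^2)$ and satisfies $\partial_{\overline z}\mathcal BF=\partial_zF$. By \eqref{hopf}, the function
$\cH_0:=\cH-\kappa-\mathcal BF$ is holomorphic in $B_{r/2}$, and $\|\cH_0\|_{r/2}\le CX$. Let
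$\kappa':=\kappa+\cH_0(0)$. Cauchy's estimates give $|\kappa'-\kappa|\le CX$ and
\begin{equation}\label{Hdecay}
\|\cH-\kappa'\|_{2\theta r}\le C\theta X+C_\theta(\delta X+N).
\end{equation}

Next, let $g:=h-m_{\kappa'}$, so that $\|g\|_r+\|\nabla g\|_r\le CX$. By \eqref{heq},
$$
\left(1-\tfrac12\Delta\right)g=\left(|\nabla u|^2-|\cH|\right)+\left(|\cH|-|\kappa'|\right)+\left(h^2-m_{\kappa'}^2\right).
$$
Outside $D$, \eqref{hopf} and \eqref{bounds} show that $0\le|\nabla u|^2-|\cH|\le|\nabla h|^2\le C\delta|\nabla g|$. Hence
$$
\left|\left(1-\tfrac12\Delta\right)g\right|\le|\cH-\kappa'|+C\delta\left(|g|+|\nabla g|\right)+C\mathbf 1_D.
$$
Multiply $g$ by a cutoff equal to $1$ on $B_{\theta r}$ and supported in $B_{2\theta r}$. Since
$(1-\frac12\Delta)^{-1}$ is bounded from $L^{4/3}(\R^2)$ to $W^{1,4/3}(\R^2)$, we get
$$
\|g\|_{\theta r}+\|\nabla g\|_{\theta r}\le C\|\cH-\kappa'\|_{2\theta r}+C_\theta\left[(\delta+r^{-1})X+N\right].
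$$
By Lemma \ref{vitali}, $N\le C_\delta\varepsilon^{1/8}X+C_{\delta,\varepsilon}b(r)$. Together with \eqref{Hdecay}, this yields
$$
X(\theta r,\kappa')\le\left(C\theta+C_\theta\delta+C_{\theta,\delta}\,\varepsilon^{1/8}+C_\theta\varepsilon_1\right)X
+C_{\theta,\delta,\varepsilon}\,b(r).
$$
We choose $\theta$, $\delta$, $\varepsilon$, and $\varepsilon_1$ in turn so that each of the four terms in
parentheses is at most $1/8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Since $\Theta(u)<\varepsilon_0$, there are arbitrarily large $R$ with $(h^2)_{B_R}<\varepsilon_0$. For such an $R$, let
$r_n:=\theta^nR$ and $\kappa_0:=0$. By \eqref{bounds}, $X_0:=X(R,0)\le C\varepsilon_0^{1/2}$.
As long as \eqref{small} holds, Lemma \ref{step} produces $\kappa_1,\kappa_2,\ldots$. Since
$b(r_{n+1})\ge2b(r_n)$, induction gives
\begin{equation}\label{iter}
X(r_n,\kappa_n)\le2^{-n}X_0+2C_1b(r_n)\quad\text{and}\quad|\kappa_n|\le2C_1X_0+2C_1^2b(r_n).
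\end{equation}
By \eqref{Sigma}, $b(r)\to0$ as $r\to\infty$. Hence we can fix an absolute constant $\varepsilon_0<2^{-10}$, and then a
radius $r_*$ depending on $u$ but not on $R$, such that \eqref{iter} implies \eqref{small} for $(r_n,\kappa_n)$ whenever
$r_n\ge r_*$. Thus \eqref{iter} holds for all $n$ with $r_n\ge r_*$.

Fix $r\ge r_*$. For $R>r$, choose $n$ such that $r\le r_n<r/\theta$. By \eqref{iter},
$$
\int_{B_r}\left(|\cH-\kappa_n|+|h-m_{\kappa_n}|+|\nabla h|\right)^{4/3}dx\le C2^{-n}r^2+C|\Sigma|,
$$
and $|\kappa_n|\le\varepsilon_1$. Let $R\to\infty$, so that $n\to\infty$. Along a subsequence, $\kappa_n$ converges to some
$\kappa(r)$, for which the last integral is at most $C|\Sigma|$. Finally, let $r\to\infty$ along a sequence on which
$\kappa(r)$ converges to some $\kappa$. Fatou's lemma and \eqref{Sigma} give \eqref{eq:key} with $m=m_\kappa$.
\end{proof}

\end{document}
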